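\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[textwidth=16.0cm,textheight=22.0cm,centering]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[The $k$-Hessian equation with measurable density]
{Interior regularity for the $k$-Hessian equation with bounded measurable density}
\author{Claude}
\date{Autonomous unpublished manuscript}
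\subjclass[2020]{Primary 35J60; Secondary 35B65, 35R35.}
\keywords{$k$-Hessian equation, interior $W^{2,p}$ regularity, partial regularity, obstacle problem, Dini continuity.}

\begin{abstract}
We establish interior regularity for continuous $k$-convex solutions of $\sigma_k(D^2u)=f$, $2\le k\le n$, when $f$ is merely measurable and $0<\lambda\le f\le\Lambda$.
Outside a closed set of $(n-1)$-dimensional Hausdorff measure zero, every solution is locally $C^{1,\alpha}$ and $W^{2,p}$ for an explicit range of $p>1$.
This set is empty under the Sobolev or H\"older hypothesis used by Lyu for continuous densities.
With $p_*=(\sqrt\Lambda+\sqrt\lambda)/(\sqrt\Lambda-\sqrt\lambda)$, the range is $p<p_*$ for $k=2$ and $p<\max\{p_*-1,1+(p_*-1)/(3k)\}$ for $k\ge3$, while $p=p_*$ fails for every $k$.
If $f$ is Dini continuous, the solution is $C^2$ outside the same set.
\end{abstract}
\maketitle

\section{Introduction}

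This paper concerns the $k$-Hessian equation
\begin{equation}\label{eq}
\sigma_k(D^2u)=f\quad\text{in }\Omega\subset\mathbb R^n,\qquad 2\le k\le n,
\end{equation}
with a density that need not be continuous. Here $\sigma_k(H)$ is the $k$-th elementary symmetric function of the eigenvalues of $H$. Let $\Gamma_k$ be the cone of symmetric matrices with $\sigma_1,\dots,\sigma_k>0$. A $C^2$ function is admissible if its Hessian lies in $\Gamma_k$, and $\Phi^k(\Omega)$ consists of the continuous functions with $D^2u\in\overline\Gamma_k$ in the viscosity sense. We read \eqref{eq} in terms of the Hessian measure $\mu_k$ of Trudinger-Wang \cite{TW1,TW2} and assume
\begin{equation}\label{dens}
u\in\Phi^k(\Omega),\qquad \mu_k[u]=f\,dx,\qquad b\le f\le Kb\quad\text{a.e.\ in }\Omega,
\end{equation}
where $b$ is a positive continuous function and $K>1$ is a constant. If $0<\lambda\le f\le\Lambda$, one may take $K=\Lambda/\lambda$. If $f$ is positive and continuous, one may take any $K>1$.

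For positive continuous $f$, Lyu \cite[Theorem 1.2]{Lyu} proved that $u\in W^{2,p}_\loc(\Omega)$ for all finite $p$, provided that
\begin{equation}\label{hyp}
u\in W^{2,k(k-1)/2}_\loc(\Omega)\qquad\text{or}\qquad u\in C^{1,\beta}_\loc(\Omega)\ \text{ for some }\beta>1-2/k .
\end{equation}
For H\"older densities, Jin-Liu-Zhang \cite{JLZ} replaced the second alternative by a weaker condition on radial averages. We remove the continuity of $f$, and we show that without \eqref{hyp} regularity can fail only on a small set.

For a ball $B\Subset\Omega$, let $H_Bu\ge u$ be the solution of $\mu_k=0$ in $B$ that equals $u$ on $\partial B$. As in \cite{Lyu}, the inequality $H_Bu>u$ replaces strict convexity. Define the relatively closed set
\[
\Sigma:=\{x\in\Omega:\ H_Bu(x)=u(x)\text{ for every ball }B\Subset\Omega\text{ containing }x\}.
\]
For $k=n$, Mooney \cite{M1} showed that strict convexity holds outside an $\mathcal H^{n-1}$-null set. Hu \cite{Hu} obtained this bound for the singular set of convex solutions of $\sigma_k=1$. For $k=2$, such a bound on a contact set is a step in the work of Chen-Zhou-Zhu \cite{CZZ}. We prove it for all $k$ without convexity.

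\begin{theorem}\label{T1}
If $u$ satisfies \eqref{dens}, then $\mathcal H^{n-1}(\Sigma)=0$. If moreover $k=2$ or \eqref{hyp} holds, then $\Sigma$ is empty.
\end{theorem}

We turn to the integrability of the Hessian. For densities between two positive constants, $W^{2,1+\eps}$ regularity is due to De Philippis-Figalli-Savin \cite{DPFS} and Schmidt \cite{Sch} for strictly convex solutions with $k=n$, and to Lyu \cite{Lyu2} and He \cite{He} for $k=2$. For $k=n$ the critical exponent is now known to be
\[
p_K:=\frac{\sqrt K+1}{\sqrt K-1}.
\]
This was proved by Lu-Yan-Yu-Zhou \cite{LYYZ} in the plane and in \cite{MA} in all dimensions. For $3\le k\le n-1$ we know of no earlier result with an exponent $p>1$ for arbitrary $K$. Our main result is the following.

\begin{theorem}\label{T2}
If $u$ satisfies \eqref{dens}, then $u\in W^{2,p}_\loc(\Omega\setminus\Sigma)$ for
\[
1\le p<p_K\quad\text{if }k=2,\qquad\quad
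1\le p<\max\Big\{p_K-1,\ 1+\frac{p_K-1}{3k}\Big\}\quad\text{if }k\ge3 .
\]
\end{theorem}

Since $p_K\to\infty$ as $K\downarrow1$, Theorems \ref{T1} and \ref{T2} contain Lyu's regularity result. Example \ref{ex} shows that $p=p_K$ fails for all $k$ and $n$, even when $\Sigma$ is empty. Thus the range is optimal for $k=2$ in every dimension. For $k\ge3$ its endpoint is within one of the optimal exponent, and its excess over $1$ has the optimal order $K^{-1/2}$ as $K\to\infty$. We have not been able to decide whether all $p<p_K$ are allowed when $3\le k\le n-1$.

For $k\ge3$ the set $\Sigma$ must be excluded, and the dimension $n-1$ cannot be lowered. Both facts follow from Mooney's solutions $v$ of $\det D^2v=1$ in three variables \cite{M1,M2}, by passing to $v+(x_4^2+\dots+x_k^2)/2$.

H\"older continuity of the gradient for such densities was proved by Caffarelli \cite{C91} for strictly convex solutions with $k=n$, and in \cite{Lyu2,He} for $k=2$. Results for convex solutions with general $k$ are reviewed in \cite[Section 1]{Lyu2}.

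\begin{theorem}\label{T3}
If $u$ satisfies \eqref{dens}, then $u\in C^{1,\alpha}_\loc(\Omega\setminus\Sigma)$ with $\alpha=c(n,k)/K>0$.
\end{theorem}

Finally, Lyu \cite[Theorem 1.3]{Lyu} bounded the Hessian when the square root of the modulus of continuity $\omega$ of $f$ satisfies the Dini condition. The Dini condition itself, $\int_0^1\omega(r)\,dr/r<\infty$, is known to suffice for $k=n$ (see Jian-Wang \cite{JW}) and for $k=2$ (Hung-Liu-Trudinger \cite{HLT}). It suffices for every $k$.

\begin{theorem}\label{T4}
If $u$ satisfies \eqref{dens} and $f$ is locally Dini continuous, then $u\in C^2(\Omega\setminus\Sigma)$.
\end{theorem}

Our main tool is the least function $v\ge u$ with $\Delta v\le P$. Its Hessian is harmonic in $\{v>u\}$, so concavity makes $v$ a $k$-convex function with a lower density bound. We measure how fast $\{v>u\}$ shrinks as $P$ increases. Obstacle problems were used in place of the Calder\'on-Zygmund decomposition by Ouyang-Spector-Stockdale \cite{OSS}, and one appears together with the partial Legendre transform in \cite{MA}. The function $v$ is also related to the supremum of mollifications in \cite[Section 2.2]{Lyu}. Comparing $u$ with a function of bounded Laplacian through mixed Hessian integrals is an idea of \cite{CZZ,Lyu}. We localize with a Pogorelov weight, as in Chou-Wang \cite{CW} and \cite{Lyu}.

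Section 2 collects preliminaries, and Section 3 treats the set $\Sigma$. The weighted obstacle problem is solved in Section 4. Theorems \ref{T2}, \ref{T3} and \ref{T4} are proved in Sections 5, 6 and 7, respectively.

\section{Preliminaries}

\subsection{Relative eigenvalues}

Put $G=\sigma_k^{1/k}$. Both $G$ and $(\sigma_k/\sigma_1)^{1/(k-1)}$ are concave on $\Gamma_k$, and the Frobenius norm satisfies $\|H\|\le\tr H$ on $\overline\Gamma_k$. Let $H\in\Gamma_k$ and $Z\in\overline\Gamma_k$. By G\aa rding \cite{Ga}, the polynomial $\mu\mapsto\sigma_k(Z-\mu H)$ has roots $0\le\mu_1\le\dots\le\mu_k$, and $Z-\mu_1H$ and $\mu_kH-Z$ lie in $\overline\Gamma_k$. Comparing coefficients and taking traces, we get
\begin{equation}\label{rel}
\prod_i\mu_i=\frac{\sigma_k(Z)}{\sigma_k(H)},\qquad
\sum_i\mu_i=\frac{k\,DG(H)[Z]}{G(H)},\qquad
\frac{\tr Z}{\tr H}\le\mu_k .
\end{equation}
In particular,
\begin{equation}\label{mix}
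DG(H)[Z]\ge G(Z),\qquad DG(H)[Z]\ge\frac{G(H)}{k}\,\frac{\tr Z}{\tr H}.
\end{equation}
If $Z\ge H$, then $\mu_1\ge1$, so
\begin{equation}\label{mono}
\frac{\tr Z}{\tr H}\le\frac{\sigma_k(Z)}{\sigma_k(H)}\qquad\text{whenever }Z\ge H .
\end{equation}
The function $G$ is the geometric mean of $(\sigma_k/\sigma_1)^{1/(k-1)}$ and $\sigma_1$ with weights $1-1/k$ and $1/k$. Differentiating twice gives, for every symmetric $Z$,
\begin{equation}\label{conc}
-D^2G(H)[Z,Z]\ge\frac{G(H)}{k-1}\Big(\frac{DG(H)[Z]}{G(H)}-\frac{\tr Z}{\tr H}\Big)^2 .
\end{equation}

\subsection{Nonnegative $C^{1,1}$ functions}

Part (a) below goes back to Caffarelli \cite{C77}. We prove it because our right-hand side has no sign.

\begin{lemma}\label{fb}
Let $0\le w\in C^{1,1}(\mathbb R^n)$ have compact support, and let $E=\{w>0\}$.
\begin{enumerate}
\item[(a)] If $\Delta w=q$ in $E$ with $q$ H\"older continuous on $\overline E$, then $D^2w(x)\ge-o(1)I$ as $x\in E$ approaches $\partial E$.
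\item[(b)] If $\psi$ and $a\ge0$ are bounded and continuous in $E$ and $\Delta\psi\ge-a$ in distributions there, then $\int_E\psi\Delta w\ge-\int_Eaw$.
\item[(c)] If $u$ is smooth near $\overline E$, then $\int_ED\sigma_k(D^2u)[D^2w]=0$ and $\int_E\sigma_k(D^2u+D^2w)=\int_E\sigma_k(D^2u)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Since $D^2w$ is bounded, it suffices to treat a fixed unit vector $e$. Suppose that $\liminf_{x\to\partial E}w_{ee}=-\ell<0$, and let $x_j\in E$ realize this limit. Put $d_j=\operatorname{dist}(x_j,\partial E)$. A subsequence of $d_j^{-2}w(x_j+d_j\,\cdot)$ converges in $C^1_\loc(\mathbb R^n)$ to some $w_\infty\ge0$. On $O=B_1\cup\{w_\infty>0\}$ the convergence is locally $C^2$, $\Delta w_\infty$ is constant, and $\partial_{ee}w_\infty\ge-\ell$ with equality at $0$. Hence $\partial_{ee}w_\infty=-\ell$ on the component of $O$ containing $B_1$. Along $\mathbb Re$, the function $w_\infty$ then reaches zero with nonzero slope. This is impossible for a nonnegative $C^1$ function.

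(b) Take a smooth convex $\eta$ with $\eta=0$ on $(-\infty,1]$ and $\eta'=1$ on $[2,\infty)$. Then $w_\delta=\delta\eta(w/\delta)\le w$ has compact support in $E$, so $\int\psi\Delta w_\delta\ge-\int aw$. Since $|\nabla w|^2\le2\|D^2w\|_{L^\infty}w$, we have $\Delta w_\delta\to\Delta w$ boundedly a.e.\ in $E$.

(c) The Newton tensors are divergence free, and $D^2w=0$ a.e.\ outside $E$.
\end{proof}

\subsection{Reduction to smooth solutions}

We use weak continuity, comparison and solvability on balls for Hessian measures \cite{TW1,TW2}. We also use the gradient estimate of Liu-Ma-Zang \cite[Corollary 1.4]{LMZ} (see also He \cite[Theorem 1.1]{He}): if $\mu_k[u]=f\,dx$, the Lipschitz norm of $u$ on a smaller ball is bounded in terms of $n$, $k$, the radii, $\sup|u|$ and $\sup f$.

Let $u$ satisfy \eqref{dens} and let $B_0\Subset\Omega$ be a ball. After an arbitrarily small increase of $K$, which does not affect our theorems, we may take $b$ smooth on $\overline B_0$. Choose smooth $f_j\to f$ a.e.\ with $b\le f_j\le Kb$, and smooth boundary values converging uniformly to $u$. Let $U_j\in C^\infty(\overline B_0)$ be the corresponding admissible solutions \cite{CNS}. They lie between the solutions with constant densities $\min b$ and $K\max b$, and they are locally uniformly Lipschitz. Weak continuity and uniqueness give $U_j\to u$ uniformly.

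If $x_0\notin\Sigma$, choose $B_0$ with $H_{B_0}u(x_0)>u(x_0)$. By \cite[(3.3)]{Lyu}, there is an admissible $W\in C^\infty(\overline B_0)$ with $W(x_0)>u(x_0)$ and $W<u$ on $\partial B_0$. Take a slightly smaller ball $B$. For a fixed $L\ge1$ and all large $j$, the function $U_j$, renamed $u$, satisfies
\begin{equation}\label{H}
\begin{gathered}
u\in C^\infty(\overline B)\text{ is admissible},\qquad b\le f:=\sigma_k(D^2u)\le Kb,\\
u>W\text{ on }\partial B,\qquad |u|,\,|\nabla u|,\,|W|,\,|\nabla W|\le L .
\end{gathered}
\end{equation}
Moreover, $W-U_j$ has a uniform positive lower bound near $x_0$. So for Theorems \ref{T2} and \ref{T3} it suffices to prove a priori estimates under \eqref{H}, on sets where $W-u$ is bounded away from zero. In these estimates, $C$, $c$ and $P_0$ depend only on $n,k,K,B,b,W,L$ and the chosen exponents.

\section{The size of the singular set}

\begin{proof}[Proof of Theorem \ref{T1}]
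Fix a ball $B\Subset\Omega$ and put $\lambda=\min_{\overline B}b$. Let $V_1$ and $V_2$ be the solutions in $B$ with densities $\lambda$ and $\lambda/2$ and boundary values $u$. Then $u\le V_1\le V_2\le H_Bu$, so $w=V_2-V_1\ge0$ vanishes on $\Sigma\cap B$.

Fix $0\le\zeta\in C_c^\infty(B)$. For smooth $k$-convex $U$ and $V$,
\[
\int\zeta\big(\sigma_k(D^2U)-\sigma_k(D^2V)\big)=\int_0^1\!\!\int(U-V)\,D\sigma_k\big(sD^2U+(1-s)D^2V\big)[D^2\zeta]\,dx\,ds .
\]
The matrix $D\sigma_k$ is nonnegative with trace $(n-k+1)\sigma_{k-1}$, whose local integral is controlled by the supremum norm \cite[(2.12)]{TW1}. Apply this to mollifications of $V=V_2$ and $U=\max\{V_2,V_1+t\}$, where $0<t<1$. Since $0\le U-V\le t$,
\[
\int\zeta\,d\mu_k[U]-\frac\lambda2\int\zeta\,dx\le Ct .
\]
The measure $\mu_k[U]$ has density $\lambda$ on $\{w<t\}$ and $\lambda/2$ on $\{w>t\}$. Hence
\begin{equation}\label{tube}
\int_{\{w<t\}}\zeta\,dx\le Ct,
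\end{equation}
first when $|\{w=t\}|=0$, and then for all $t$ by monotonicity.

The function $w$ is locally Lipschitz. It is also in $W^{2,1}_\loc(B)$, since by \cite[Theorem 1.1]{Lyu} this holds for every solution whose density lies between positive constants. Therefore $r^{1-n}\int_{B_r(x)}\|D^2w\|\to0$ for $\mathcal H^{n-1}$-a.e.\ $x$ (see \cite[Section 2.4.3]{EG}). Let $x$ be such a point with $w(x)=0$. Every limit of $w(x+r\,\cdot)/r$ is affine, nonnegative and zero at the origin. Thus $w(y)=o(|y-x|)$.

Let $Z$ be the set of these points in a fixed compact subset of $B$, and take $\zeta=1$ near that subset. Given $\eps>0$, let $Z_j$ consist of the $x\in Z$ such that $w<\eps r$ on $B_r(x)$ for all $r<1/j$. By \eqref{tube}, the $r$-neighborhood of $Z_j$ has volume at most $C\eps r$ for small $r$. Hence $\mathcal H^{n-1}(Z_j)\le C\eps$. The sets $Z_j$ increase to $Z$ and $\eps$ is arbitrary, so $\mathcal H^{n-1}(\Sigma\cap B)=0$.

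The second assertion is essentially Lyu's. Lemmas 3.1 and 3.4 of \cite{Lyu} state that \eqref{hyp} implies $H_Bu>u$ at the center of every ball $B\Subset\Omega$. They assume $f$ continuous, but $f$ enters their proofs only through \cite[(3.4)]{Lyu}: mollifications of $u$ are admissible and satisfy $\sigma_k\ge\lambda$ if $f\ge\lambda$. Under \eqref{dens} this follows by mollifying the $U_j$, using the concavity of $G$, and letting $j\to\infty$. For $k=2$, condition \eqref{hyp} holds because $u\in W^{2,1}_\loc$.
\end{proof}

\section{A weighted obstacle problem}

\begin{proposition}\label{obs}
Assume \eqref{H}. Let $P\ge P_0$, $A=P^{3/4}$ and $0\le\kappa\le P^{5/2}$. There is $v\in C^{1,1}(\overline B)$ with $u\le v\le L$ and $|\nabla v|\le L$ such that
\[
w:=v-u,\qquad \rho:=W-v,\qquad E:=\{w>0\}
\]
have the following properties.
\begin{enumerate}
\item[(i)] $E\Subset B\cap\{\rho>0\}$, $v\in C^\infty(E)$, and
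\begin{equation}\label{op}
\rho^2\Delta v+A|\nabla v|^2\le P+\kappa w\quad\text{a.e.\ in }\{\rho>0\},\ \text{ with equality in }E.
\end{equation}
\item[(ii)] $Pw+\kappa w^2\le C\rho^2$ in $E$.
\item[(iii)] $D^2v\in\Gamma_k$ and $\sigma_k(D^2v)\ge b$ in $E$.
\end{enumerate}
\end{proposition}

\subsection{Construction}

We first prove (i) and (ii). Take $P_0$ so large that $2AL^2\le P/2$. Let $\chi\le2L^2$ be smooth and nondecreasing with $\chi(s)=s$ for $s\le L^2$. For $\tau>0$ put
\[
\Psi[v]=\frac{P+\kappa(v-u)-A\chi(|\nabla v|^2)}{\max\{W-v,\tau\}^2}.
\]
Given $\tilde v\in C^1(\overline B)$ with $u\le\tilde v\le L$, solve the classical obstacle problem
\[
\min\{\Psi[\tilde v]-\Delta v,\ v-u\}=0\quad\text{in }B,\qquad v=u\quad\text{on }\partial B
\]
(see \cite[Chapter 1]{Fr}). The solution satisfies $0\le\Delta v\le\sup\Psi[\tilde v]$. So $u\le v\le L$, and $v$ is bounded in every $W^{2,q}(B)$ independently of $\tilde v$. Schauder's theorem gives a fixed point $v$. Since $\Psi[v]-\Delta u$ is H\"older continuous, $v\in C^{1,1}_\loc(B)$ (see \cite{ALS}).

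Fix a mollification $\eta$ of $(s-5/2)_+$ with $(s-3)_+\le\eta\le(s-2)_+$, and set $\bar v=u+\tau\eta((W-u)/\tau)$. A positive maximum of $v-\bar v$ would lie in $E$. There $W-v\le3\tau$, and so $P/(18\tau^2)\le\Delta v\le\Delta\bar v=O(1/\tau)$. Choosing $\tau$ small, depending on $u$, we conclude that $w\le(W-u-2\tau)_+$. Hence $E\Subset B$ and $\rho\ge2\tau$ on $E$, and $v$ is smooth in $E$.

Outside $E$ we have $\nabla v=\nabla u$. If $\max|\nabla v|>L$, then at a maximum point
\[
0\ge\nabla v\cdot\nabla\Delta v=\frac\kappa{\rho^2}\nabla v\cdot(\nabla v-\nabla u)+\frac{2\Delta v}\rho\nabla v\cdot(\nabla v-\nabla W)>0 .
\]
Thus $|\nabla v|\le L$, and (i) follows.

For $x\in E$ put $r=w(x)/(4L)$. On $B_r(x)$ we have $w\ge w(x)/2$ and $\rho\le\rho(x)+w(x)$. By the divergence theorem, the mean of $\Delta v$ over this ball is at most $nL/r$. Hence $(P+\kappa w)w\le C(\rho+w)^2$ at $x$. Since $w\le2L$, this gives (ii) for large $P_0$.

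\subsection{Preservation of admissibility}

Write $T=\Delta v$. In $E$ we have $\rho^2T\ge P/2$ and $\rho\le2L$. Differentiating \eqref{op} gives
\begin{equation}\label{d1}
\rho^2\nabla T=\kappa\nabla w-2\rho T\nabla\rho-2A\,D^2v\,\nabla v .
\end{equation}

\begin{lemma}\label{pog}
Let $s\ge0$ be constant. At each point of $E$ where $H=D^2v+sI\in\Gamma_k$, the function $h=G(H)$ satisfies
\[
\rho^2\Delta h+\frac{\rho^2h}{k-1}\Big|\nabla\log\frac h{\tr H}\Big|^2\le CA|\nabla h|+\kappa\big(h-DG(H)[D^2u]\big)-cP .
\]
\end{lemma}

\begin{proof}
Choose coordinates in which $D^2v=\operatorname{diag}(\lambda_i)$ and $DG(H)=\operatorname{diag}(F_i)$ at the point. Put
\[
\cL=\sum_iF_i\partial_{ii},\qquad\cT=\sum_iF_i\ge G(I),\qquad\cQ=\sum_iF_i\lambda_i^2 .
\]
For $i\ne j$, let $c_{ij}\ge0$ be $h^{1-k}/k$ times $\sigma_{k-2}$ of the eigenvalues of $H$ other than the $i$-th and $j$-th. Then $F_i-F_j=c_{ij}(\lambda_j-\lambda_i)$.

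Since the $F_i$ and the $\lambda_i$ are oppositely ordered, $n\cL v\le T\cT$. Hence $h=\cL v+s\cT\ge(T+ns)\cL v/T$. By \eqref{mix} with $Z$ of rank one, $h\le k(T+ns)\min_iF_i$. Therefore
\begin{equation}\label{Lv}
\cL v\le kT\min_iF_i\le kn\cQ/T .
\end{equation}

The form $-D^2G(H)[Z,Z]$ equals its value on the diagonal part of $Z$ plus $\sum_{i\ne j}c_{ij}Z_{ij}^2$. Taking $Z=D^2v_m$, summing over $m$, and applying \eqref{conc} to the diagonal parts, we obtain
\[
\cL T\ge\Delta h+\mathcal R+2\sum_{i\ne j}c_{ij}v_{ijj}^2,\qquad
\mathcal R:=\frac h{k-1}\Big|\nabla\log\frac h{\tr H}\Big|^2 .
\]
Fix $\eps_0>0$ with $D^2W-\eps_0I\in\Gamma_k$ on $\overline B$, so that $\cL W\ge\eps_0\cT$. Applying $\cL$ to the equality in \eqref{op} and using $\cL v\le h$ gives
\begin{equation}\label{sum}
\rho^2(\Delta h+\mathcal R)+\sum_iJ_i+2\rho T(\eps_0\cT-\cL v)+2A\cQ\le2AL|\nabla h|+\kappa(h-\cL u),
\end{equation}
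where
\[
J_i=2\rho^2\sum_{j\ne i}c_{ij}v_{ijj}^2+4\rho\rho_iF_iT_i+2TF_i\rho_i^2 .
\]
Let $\theta>0$ be a small constant.

Suppose first that $|\lambda_i|\le\theta\rho T$. We use the identities
\[
F_iT_i=h_i+\sum_{j\ne i}c_{ij}(\lambda_j-\lambda_i)v_{ijj},\qquad
\sum_{j\ne i}c_{ij}(\lambda_j-\lambda_i)^2=F_iT+\lambda_i(\cT-nF_i)-\cL v .
\]
Completing the square in each $v_{ijj}$ yields
\begin{align*}
J_i&\ge4\rho\rho_ih_i-2\rho_i^2\sum_{j\ne i}c_{ij}(\lambda_j-\lambda_i)^2+2TF_i\rho_i^2\\
&\ge-C|\nabla h|-C\theta\rho T\cT+2\rho_i^2\cL v .
\end{align*}
Fix $\theta$ so that $nC\theta\le\eps_0$.

Suppose next that $|\lambda_i|>\theta\rho T$. Then $\rho|\lambda_i|\ge\theta P/2$, and \eqref{d1} gives
\[
J_i\ge-CF_i\Big(\frac\kappa\rho+T+\frac{A|\lambda_i|}\rho\Big)
\ge-C\Big(\frac\kappa{P^2}+\frac1P+\frac AP\Big)F_i\lambda_i^2\ge-AF_i\lambda_i^2
\]
for large $P_0$, because $\kappa/P^2\le P^{1/2}$.

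Insert these bounds in \eqref{sum}. The terms containing $\cL v$ add up to $-a\cL v$ with $0\le a\le2\rho T$, since $\rho T\ge cP$. By \eqref{Lv}, they are absorbed by the remaining term $A\cQ$. We are left with $\eps_0\rho T\cT\ge cP$ on the left-hand side, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{obs}(iii)]
For $x\in E$, let $s(x)$ be the unique real number with $D^2v+sI\in\Gamma_k$ and $\sigma_k(D^2v+sI)=b$ at $x$. This function is continuous, and $\limsup_{x\to\partial E}s\le0$ by Lemma \ref{fb}(a). Suppose that it has a positive maximum $s_0$ at $x$. Then $h=G(D^2v+s_0I)$ touches $b^{1/k}$ from above at $x$. At this point $|\nabla h|\le C$, $\Delta h\ge-C$, and $h\le G(D^2u)\le DG(H)[D^2u]$. Lemma \ref{pog} gives $cP\le CA+C$, which is false for large $P_0$. Hence $s\le0$.
\end{proof}

\section{Interior $W^{2,p}$ regularity}

Assume \eqref{H} and put $X=(W-u)_+^2\Delta u$. We use Proposition \ref{obs} with $\kappa=0$, and write $v_P$ and $E_P$ when the level matters. By \eqref{op},
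\begin{equation}\label{lev}
X\le P\quad\text{a.e.\ outside }E_P,\qquad P-AL^2\le\rho^2T\le P\quad\text{in }E_P .
\end{equation}

\subsection{Decay of the noncontact set}

For $M>1$ and $0<\vartheta\le1$ define
\[
\psi(z)=\frac M\vartheta\Big(1-\Big(\frac zM\Big)^\vartheta\Big)_+,\qquad
\frac1{p(\vartheta,M)}=\max_{1\le z\le M}\frac{(z-1)\psi(z)}{z(M-1)} .
\]
The function $\psi$ is convex, and $(z-\phi)/(M-\phi)\le(z-1)/(M-1)$ for $1\le\phi<z\le M$. Hence
\begin{equation}\label{psi}
\psi(z)\ge M-z,\qquad\psi(z)\Big(1-\frac\phi z\Big)_+\le\frac{M-\phi}{p(\vartheta,M)}\qquad(z\ge1,\ 1\le\phi\le M).
\end{equation}

\begin{proposition}\label{decay}
If $M>K$ and $0<\vartheta<1/(k-1)$, then $|E_P|\le CP^{-p(\vartheta,M)}$ for $P\ge P_0$. Here $C$ may depend on $M$ and $\vartheta$.
\end{proposition}

\begin{proof}
Fix $P$ and let $0<\eps<1$. Primes refer to the level $P'=P+\eps$. Put $y=v-v'$.

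\emph{Step 1: comparison of the two levels.}
A positive maximum of $v'-v$ would lie in $E'$. There the gradients agree and $0<\rho'<\rho$. By \eqref{op}, $\Delta(v'-v)>0$ a.e.\ nearby, which is impossible. Thus $y\ge0$, $E'\subset E$, and $y=0$ outside $E$. Since $\rho'\ge\rho$ and $\Delta v'\ge0$, \eqref{op} also gives
\begin{equation}\label{ysub}
\rho^2\Delta y\ge-\eps-2LA|\nabla y|\quad\text{a.e.\ in }E .
\end{equation}

By \eqref{d1} and $\|D^2v\|\le T$, we have $\rho^2|\nabla T|\le CAT$. The function $\Theta=\rho^2(2L^2-|\nabla v|^2)$ therefore satisfies $\Delta\Theta\le-2\rho^2T^2/n+CAT$ and $|\nabla\Theta|\le CP$ in $E$. For large $P_0$,
\[
\rho^2\Delta\Theta+2LA|\nabla\Theta|\le-P^2/(4n).
\]
Hence $y-5n\eps P^{-2}\Theta$ has no positive maximum in $E$, and
\begin{equation}\label{ysup}
0\le y\le C\eps P^{-2}\rho^2\quad\text{in }E .
\end{equation}
Testing \eqref{ysub} with $y/\rho^2$ now gives $\int|\nabla y|^2\le C\eps P^{-2}\int_E(\eps+A|\nabla y|)$. It follows that $\int|\nabla y|^2\le C\eps^2P^{-2}|E|$, and so
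\begin{equation}\label{ygrad}
A\int|\nabla y|\le C\eps P^{-1/4}|E| .
\end{equation}
In $E'$, equality holds in \eqref{op} at both levels, and $(\rho/\rho')^2\ge1-C\eps P^{-2}$ by \eqref{ysup}. Thus
\begin{equation}\label{yin}
\rho^2\Delta y\le-\eps+C\eps P^{-1/4}+2LA|\nabla y|\quad\text{in }E' .
\end{equation}

\emph{Step 2: a test function.}
Let $z=\sigma_k(D^2v)/b\ge1$ in $E$. Lemma \ref{pog} with $s=0$, together with $|\nabla\log T|\le CA\rho^{-2}$, gives
\[
\Delta\log z\le-\frac1{k-1}|\nabla\log z|^2+CA\rho^{-2}\big(1+|\nabla\log z|\big).
\]
Since $\vartheta<1/(k-1)$, we get $\Delta\psi(z)\ge c|\nabla\log z|^2-CA^2\rho^{-4}$ on $\{z<M\}$. We also have $|\nabla(b\rho^2)|\le C\rho$ and $|\Delta(b\rho^2)|\le CP/\rho$. Hence
\[
\Delta\big(b\rho^2\psi(z)\big)\ge-CA^2\rho^{-2}
\]
on $\{z<M\}$, and by Kato's inequality in distributions on $E$. Apply Lemma \ref{fb}(b) to $y$. By \eqref{ysup},
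\[
\int_Eb\rho^2\psi(z)\Delta y\ge-C\eps P^{-1/2}|E| .
\]
Since $\Delta y=\Delta w$ a.e.\ in $E\setminus E'$, \eqref{ygrad} and \eqref{yin} yield
\begin{equation}\label{flux}
\int_{E\setminus E'}b\,\psi(z)\rho^2\Delta w\ge\eps\int_{E'}b\,\psi(z)-C\eps P^{-1/4}|E| .
\end{equation}

\emph{Step 3: the limit $\eps\downarrow0$.}
Here $u$ and $P$ stay fixed. On $E\setminus E'$ we have $0<w=y\le C\eps$. So this set approaches $\partial E$, and its measure tends to zero. Put $\phi=f/b\in[1,K]$. The Hessians of $u$ and $v$ lie in a compact subset of $\Gamma_k$. Lemma \ref{fb}(a) and \eqref{mono} therefore give $\Delta u/T\ge\phi/z-o(1)$ uniformly on $E\setminus E'$. By \eqref{lev} and \eqref{psi}, with $p=p(\vartheta,M)$,
\[
\psi(z)\rho^2\Delta w\le P\psi(z)\Big(1-\frac\phi z\Big)_++o(1)\le\Big(\frac Pp+o(1)\Big)(M-\phi)\quad\text{on }E\setminus E' .
\]
Set $I(P)=\int_{E_P}(Mb-f)$. This function is nonincreasing and comparable to $|E_P|$. By \eqref{psi} and Lemma \ref{fb}(c),
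\[
\int_Eb\,\psi(z)\ge\int_E\big(Mb-\sigma_k(D^2v)\big)=I(P).
\]
Thus \eqref{flux} implies
\[
\liminf_{\eps\downarrow0}\frac{I(P)-I(P+\eps)}\eps\ge\frac{p-CP^{-1/4}}P\,I(P).
\]
Since $I$ is monotone, we may integrate this inequality to get $I(P)\le CP^{-p}$.
\end{proof}

\subsection{A reverse H\"older inequality}

The next estimate is the better one when $k\ge3$ and $K$ is large. The integration over levels follows Gehring \cite{Ge}.

\begin{proposition}\label{rh}
If $p>1$ and $1-p^{-2}<(1-p_K^{-2})/k$, then $\int_BX^p\le C$.
\end{proposition}

\begin{proof}
Choose $\gamma>k$ with $1-p^{-2}<(1-p_K^{-2})/\gamma$. By \eqref{mix} and Lemma \ref{fb}(c),
\[
\int_Ef\frac T{\Delta u}\le\int_ED\sigma_k(D^2u)[D^2v]=k\int_Ef .
\]
Also $|\int b\rho^2\Delta w|=|\int\nabla(b\rho^2)\cdot\nabla w|\le C|E|$. Proposition \ref{obs}(ii) gives $\rho^2\Delta u\le X\le(1+C/P)\rho^2\Delta u$ in $E$. Together with \eqref{lev}, these facts show that for $Q=P+C$ and all large $P$,
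\[
\int_Eb\,(X/Q-1)\le0,\qquad\int_Ef\,(Q/X-\gamma)\le0 .
\]
At each point put $a=f/(b\gamma\sqrt K)$ and
\[
\Phi(s)=s-1+a(1/s-\gamma)=(s-s_-)(s-s_+)/s .
\]
Then $\int_Eb\,\Phi(X/Q)\le0$, and $c\le s_-<1<s_+\le C$ because $\Phi(1)<0$. Remove from $E$ the points with $X\le s_-Q$, where $\Phi\ge0$. Add the points outside $E$ with $X>s_-Q$, where $\Phi\le0$ by \eqref{lev}. We obtain
\begin{equation}\label{geh}
\int_{\{X>s_-Q\}}b\,\Phi(X/Q)\le0\qquad\text{for all }Q\ge Q_0 .
\end{equation}

Since $K^{-1/2}\le\gamma a\le K^{1/2}$,
\[
1-\Big(\frac{s_+-s_-}{s_++s_-}\Big)^2=\frac{4a}{(1+\gamma a)^2}\ge\frac{1-p_K^{-2}}\gamma>1-p^{-2}.
\]
Hence $s_+/s_-$ stays a fixed distance below $(p+1)/(p-1)$, and
\[
\int_{s_-}^\infty\Phi(s)s^{-p-1}\,ds=\frac{s_-^{1-p}}p\Big(\frac1{p-1}-\frac{s_+/s_-}{p+1}\Big)\ge c .
\]
Multiply \eqref{geh} by $Q^{p-1}$, integrate over $Q>Q_0$, and substitute $s=X/Q$. Since $|\Phi(s)|\le Cs$ for $s>s_-$, this gives $c\int X^p\le CQ_0^{p-1}\int X$. The function $X$ is bounded, so Young's inequality completes the proof.
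\end{proof}

\subsection{The range of exponents}

\begin{proof}[Proof of Theorem \ref{T2}]
By Section 2.3 and $\|D^2u\|\le\Delta u$, it suffices to bound $X$ in $L^p(B)$. Proposition \ref{decay} and \eqref{lev} do so for $p<p(\vartheta,K)$, on taking $M$ close to $K$.

For $k=2$ we may let $\vartheta\uparrow1$. The maximum of $(z-1)(K-z)/z$ is $(\sqrt K-1)^2$, so $p(1,K)=p_K$.

For $k\ge3$ use $\psi(z)\le K\log(K/z)$ with $M=K$. Put $r=\sqrt K$ and $t=r/z$. The inequalities $\log t\le t-1$ and $\log r\le(r-1)/\sqrt r$ give
\[
\Big(1-\frac1z\Big)\log\frac Kz\le\frac{(r-t)(t-1+\log r)}r\le\frac{(r-1+\log r)^2}{4r}\le\frac{(r-1)^2(r+1)}{2r^2}.
\]
Hence $p(\vartheta,K)\ge2/(r-1)=p_K-1$. If $p_K\ge17/8$, this is the larger of the two numbers in the theorem. If $p_K<17/8$ and $1<p<1+(p_K-1)/(3k)$, then
\[
1-p^{-2}\le2(p-1)<\frac{2(p_K-1)}{3k}\le\frac{1-p_K^{-2}}k,
\]
and Proposition \ref{rh} applies.
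\end{proof}

The optimality of $p_K$ in the plane is due to \cite{LYYZ}. For completeness we give a construction by staircase laminates, in the manner of Conti-Faraco-Maggi \cite{CFM}, and transfer it to all $k$ and $n$.

\begin{example}\label{ex}
For $2\le k\le n$ and $K>1$ there is a convex solution of \eqref{dens} with $b=1$ such that $\Sigma$ is empty and $u\notin W^{2,p_K}_\loc$.
\end{example}

\begin{proof}
Suppose that a smooth function has Hessian $\theta H_1+(1-\theta)H_2$ on an open set $D$, where $H_1,H_2$ are diagonal and differ only in the $i$-th entry. Add $N^{-2}\zeta(x)\varphi(Nx_i)$, with a cutoff $\zeta\in C_c^\infty(D)$, a suitable periodic $\varphi$, and $N$ large. The new Hessian is arbitrarily close to the segment $[H_1,H_2]$. It equals $H_1$ on an open set $D'\Subset D$ with $|D'|/|D|$ arbitrarily close to $\theta$.

Put $r=\sqrt K$ and $\eta_j=1/(j+j_0)$ with $j_0$ large. Starting from a quadratic on the unit disk, we build smooth convex $u_j$ with $1<\det D^2u_j<K$ and $D^2u_j=\operatorname{diag}(a_j,r/a_j)$ on an open set $D_j$. Split this matrix in the first entry, into matrices with determinants $r(1+\eta_j)$ and $1+\eta_j$. Split the former in the second entry, into matrices with determinants $r$ and $K-\eta_j$. This gives $D_{j+1}\Subset D_j$ with
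\[
a_{j+1}=(1+\eta_j)a_j,\qquad
\frac{|D_{j+1}|}{|D_j|}=1-\Big(\frac r{r-1}+\frac r{K-r}\Big)\eta_j+O(\eta_j^2)=1-p_K\eta_j+O(\eta_j^2).
\]
So $|D_j|\to0$ and $a_j^{p_K}|D_j|\ge c>0$. We may arrange that $u_j\to u_\infty$ uniformly. If $u_\infty\in W^{2,p_K}_\loc$, then $\partial_{11}u_\infty$ has mean $a_j$ on $D_j$. Jensen's inequality gives $\int_{D_j}(\partial_{11}u_\infty)^{p_K}\ge c$, which contradicts $|D_j|\to0$.

Set $u=u_\infty(x_1,x_2)+(x_3^2+\dots+x_k^2)/2$. By weak continuity, $dx\le\mu_k[u]\le K\,dx$. By Alexandrov's theorem in the plane, $u$ is strictly convex in $x'=(x_1,\dots,x_k)$. Move a given point to the origin, let $\ell$ support $u$ there, and write $x=(x',x'')$. For large $N$ and then small $\eps$, the function $\ell+\eps(N|x'|^2-|x''|^2)+\eps^2$ is admissible and lies below $u$ on a fixed small sphere. It exceeds $u$ at the origin, so $0\notin\Sigma$ by comparison.
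\end{proof}

\section{Interior $C^{1,\alpha}$ regularity}

We prove Theorem \ref{T3} by blowing up at the point and scale where $v-u$ is relatively largest.

\subsection{The blow-up limit}

Assume \eqref{H} and let $0<\alpha\le1/5$. For $\kappa\ge P_0^{5/2}$, let $v_\kappa=u+w_\kappa$ be given by Proposition \ref{obs} with $P=\kappa^{2/5}$. Put
\[
\cM=1+\sup_\kappa\kappa^{(1+\alpha)/2}\max w_\kappa .
\]
This is finite, since $\kappa w_\kappa\le\rho^2\Delta u$ at a positive maximum of $w_\kappa$.

Let $d=(W-u)(x)>0$ and $r\le cd$, and take $\kappa=d^2/r^2$. On $B_{2r}(x)$ we have $\rho\ge d/2$, so $\Delta v_\kappa\le4r^{-2}(\kappa^{-3/5}+w_\kappa)$. Testing $\Delta u=\Delta v_\kappa-\Delta w_\kappa$ with a cutoff gives
\begin{equation}\label{mor}
\int_{B_r(x)}\|D^2u\|\le\int_{B_r(x)}\Delta u\le C(n)\cM\,r^{n-2}(r/d)^{1+\alpha}.
\end{equation}
By Morrey's growth lemma, it suffices to bound $\cM$ when $\alpha=c(n,k)/K$.

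Suppose that $\cM_j\to\infty$ for a sequence $u_j$ satisfying \eqref{H}. Choose $\kappa_j$ and $x_j$ with
\[
N_j:=w_{\kappa_j}(x_j)=\max w_{\kappa_j}=(1+o(1))\cM_j\kappa_j^{-(1+\alpha)/2}.
\]
Then $\kappa_j\to\infty$. Put $d_j=(W-u_j)(x_j)$ and $r_j=d_j\kappa_j^{-1/2}$. Since $\alpha\le1/5$, and since $N_j\le Cd_j\kappa_j^{-1/2}$ by Proposition \ref{obs}(ii),
\begin{equation}\label{small}
\frac{P_j}{\kappa_jN_j}\to0,\qquad\frac{P_j}{d_j\sqrt{\kappa_j}}\to0,\qquad\frac{r_j^2}{N_j}\to0 .
\end{equation}
A hat will denote the following rescaling: subtract the tangent plane of $u_j$ at $x_j$, substitute $x=x_j+r_jy$, and divide by $N_j$. By \eqref{mor}, a subsequence of $\hat u_j$ converges in $C^1_\loc(\mathbb R^n)$ to a function $U$ with $U(0)=0$ and $\nabla U(y)=O(|y|^\alpha)$. Its Hessian is a $\overline\Gamma_k$-valued measure, and
\begin{equation}\label{mor2}
\Delta U(B_R(y))\le C(n)R^{n-1+\alpha}\quad\text{for all }y\text{ and }R .
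\end{equation}

Fix $t>0$ and use the parameter $t\kappa_j$. On bounded sets $\rho/d_j\to1$. So \eqref{op} and \eqref{small} show that $\Delta\hat v-t(\hat v-\hat u_j)\to0$ in $L^\infty_\loc$. Also $0\le\hat v-\hat u_j\le t^{-(1+\alpha)/2}+o(1)$. Hence $\hat v\to t(t-\Delta)^{-1}U$ locally uniformly and in $W^{2,2}_\loc$. Let $\cG>0$ be the decaying fundamental solution of $1-\Delta$. Evaluating at the origin gives
\[
\int U(y/\sqrt t)\,\cG(y)\,dy\le t^{-(1+\alpha)/2},
\]
with equality at $t=1$. Differentiating there, we find
\begin{equation}\label{ext}
\int U\cG=1,\qquad\int(y\cdot\nabla U-U)\,\cG=\alpha .
\end{equation}
From now on $t=1$ and $V=\cG*U$. By \eqref{mor2}, $D^2V=\cG*D^2U$ is continuous. Moreover $V-U=\cG*\Delta U$ is positive everywhere and equals one at the origin.

\subsection{Nondegeneracy of the limit}

In this subsection $c$ and $C$ depend only on $n$ and $k$. Since $V>U$, the rescaled set $E$ contains $B_3$ for large $j$. Regard
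\[
h=b(x_j)^{-1/k}G(D^2v),\qquad\cD=b(x_j)^{-1/k}DG(D^2v)[D^2u_j]
\]
as functions of $y\in B_3$. Since $D^2v\le D^2u_j$ at $x_j$, we have $h(0)\le K^{1/k}$. Lemma \ref{pog} and \eqref{small} give $\Delta h\le|\nabla h|+2h-\cD/2$ for large $j$. Therefore
\[
\Delta\sqrt h\le2\sqrt h-\frac{\cD}{4\sqrt h}.
\]
Taking spherical means, and then testing with a cutoff, we obtain
\begin{equation}\label{hint}
\int_{B_2}\sqrt h+\int_{B_1}\frac{\cD}{\sqrt h}\le CK^{1/(2k)}.
\end{equation}
So $h,\cD\le CK^{1/k}$ on a set $S_j\subset B_1$ with $|S_j|\ge|B_1|/2$. By \eqref{rel}, the least eigenvalue of $D^2u_j$ relative to $D^2v$ satisfies
\[
\mu_1\ge\frac{f/b(x_j)}{h\,(k\cD)^{k-1}}\ge\frac cK\quad\text{on }S_j
\]
(compare \cite[Lemma 2.1]{JLZ}). Let $\chi$ be a weak-$*$ limit of the indicator functions of $S_j$. Then $0\le\chi\le1$, $\int_{B_1}\chi\ge|B_1|/2$, and
\begin{equation}\label{low}
D^2U-(c/K)\chi D^2V\,dy\quad\text{is a $\overline\Gamma_k$-valued measure.}
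\end{equation}

Next we show that $U$ is convex. By \eqref{hint} and $r_j^2/N_j\to0$, we have $\sigma_k(D^2V)=0$ in $B_1$. Put $H=D^2V(0)=\int\cG\,dD^2U$. The measure $D\sigma_k(H)[D^2U]$ is nonnegative, and its integral against $\cG$ is $k\sigma_k(H)=0$. So it vanishes. If $D\sigma_k(H)$ were positive definite, Liouville's theorem would give $U=0$, contrary to \eqref{ext}. Hence $\sigma_{k-1}$ vanishes on some $n-1$ eigenvalues of $H$. So does $\sigma_k$, because $\sigma_k(H)=0$. By Rolle's theorem, at most $k-2$ of these eigenvalues are nonzero. Thus $\dim\ker H\ge n-k+1$.

The trace over a subspace of such dimension is nonnegative on $\overline\Gamma_k$ (see \cite[Section 3.1]{Lyu}). As before, the trace of $D^2U$ over $\ker H$ must vanish. So $\nabla U$ is harmonic on each translate of $\ker H$, and it is constant there by its sublinear growth. Thus $D^2U$ and $D^2V$ annihilate $\ker H$. A matrix in $\overline\Gamma_k$ of rank at most $k$ is positive semidefinite. Hence \eqref{low} becomes $D^2U\ge(c/K)\chi D^2V\ge0$.

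By \eqref{mor2} and $\int\cG\,d\Delta U=1$, there is $R=R(n)$ such that the matrix $H_R=D^2U(B_R)\ge0$ has trace at least $c$. Then $D^2V\ge cH_R$ in $B_1$. Apply the formula $y\cdot\nabla U-U+U(0)=\int_0^1s\,y^TD^2U(sy)y\,ds$ to mollifications of $U$. With \eqref{ext} it gives
\[
\alpha\ge c\int_{B_1}y^T\,dD^2U(y)\,y\ge\frac cK\int_{B_1}\chi\,y^TH_Ry\,dy\ge\frac{c_0(n,k)}K .
\]
This is false for $\alpha=\min\{1/5,c_0/2\}/K$, and Theorem \ref{T3} follows. \qed

\section{Interior $C^2$ regularity for Dini densities}

The next lemma takes the place of \cite[Lemma 5.1]{Lyu}. No Pogorelov weight is needed for it.

\begin{lemma}\label{dini}
Let $u$ be smooth and admissible on $\overline B_R$, where $R\le1$. Suppose that $g=G(D^2u)$ satisfies $0<m\le g\le1/m$ and has a nondecreasing Dini modulus $\omega$. If $M=\Delta u(0)\ge1$ and $\Delta u\le2M$ in $B_R$, then
\[
\int_{B_R}(\Delta u)^{(k+2)n}\ge c(n,k,m,\omega)\,(RM)^{2n}.
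\]
\end{lemma}

\begin{proof}
In this proof $C$ depends only on $n,k,m$. Fix $0\le\varphi\in C_c^\infty(B_1)$ with $\Delta\varphi(0)<-2$, and $N=N(n)$ with $\Delta\varphi\le N|x|^2-2$. For $M/2\le P<M$, solve
\[
\min\{P+NM|x|^2/R^2-\Delta v,\ v-u\}=0\quad\text{in }B_R,\qquad v=u\quad\text{on }\partial B_R .
\]
Comparison gives $v\le u+MR^2\varphi(x/R)$. So $E=E_P=\{v>u\}\Subset B_R$, and $v\in C^{1,1}$. The function $e(P)=|E_P|$ is nonincreasing. It is positive because $\Delta u(0)>P$. For a small $c_0\in(0,1)$ put
\[
e_0=(c_0R^2M^{-k})^n,\qquad\delta(e)=\omega(e^{1/(2n)})+M^kR^{-2}e^{1/n}.
\]
We claim that $e(M/2)>e_0$. Suppose not, and fix $P$.

Let $\tau$ vanish on $\partial B_R$ and solve $-\Delta\tau=\mathbf 1_E$. The Alexandrov maximum principle gives $0\le\tau\le Ce^{1/n}$. The matrix $H=D^2v+2NMR^{-2}\tau I$ has harmonic entries in $E$. For each $H_0\in\Gamma_k$, Lemma \ref{fb}(a), \eqref{mix} and the minimum principle give $DG(H_0)[H]\ge m$. Hence $H\in\Gamma_k$, $\|H\|\le CM$, and $h=G(H)$ is superharmonic in $E$.

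Extend $g$ by nearest-point projection, and let $g_r$ be its mollification at scale $r=e^{1/(2n)}$. Then $|g_r-g|\le\omega(r)$ and $|\Delta g_r|\le C\omega(r)r^{-2}$. The function
\[
\psi=h-g_r+\omega(r)+C\omega(r)r^{-2}\tau
\]
is superharmonic in $E$ and satisfies $h-g\le\psi\le h-g+C\delta(e)$. By Lemma \ref{fb}(a), $\psi\ge0$. In particular $h\ge g-C\delta(e)$. Lemma \ref{fb}(c) and the bound for $\tau$ give $\int_E(h^k-g^k)\le C\delta(e)e$. Therefore $\int_E|h-g|\le C\delta(e)e$, and so $\int_E\psi\le C\delta(e)e$.

Let $E'=E_{P+\eps}$ and $y=v_P-v_{P+\eps}$. Then $y\ge0$ and $\Delta y\ge-\eps$, so $y\le\eps$. We have $\Delta y=-\eps$ in $E'$, and $\Delta y=J:=\Delta v-\Delta u$ a.e.\ in $E\setminus E'$. Integrating $\Delta y$ and using Lemma \ref{fb}(b), we get
\[
\int_{E\setminus E'}J=\eps|E'|,\qquad\int_{E\setminus E'}J\psi\le\eps\int_{E'}\psi\le C\eps\delta(e)e .
\]
As $\eps\downarrow0$, the set $E\setminus E'$ approaches $\partial E$ and its measure tends to zero. On this set, Lemma \ref{fb}(a) and \eqref{mono} give $h^k\ge g^k(1+J/\Delta u)-o(1)$. Since $-\eps\le J\le CM$ and $\Delta u\le2M$, it follows that $J^2\le CMJ\psi+o(1)$ there. By the Cauchy-Schwarz inequality,
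\[
\eps^2|E'|^2\le|E\setminus E'|\big(CM\eps\delta(e)e+o(1)|E\setminus E'|\big).
\]
Thus $-de/dP\ge e/(CM\delta(e))$ for a.e.\ $P$. Integrating over $(M/2,M)$ gives
\[
\frac1C\le\int_0^{e_0}\delta(e)\frac{de}e\le2n\int_0^{\sqrt{c_0}}\omega(r)\frac{dr}r+nc_0 .
\]
This is false for small $c_0$, which proves the claim.

Finally, $\int_E\Delta u=\int_E\Delta v\ge M|E|/2$ for $E=E_{M/2}$. Jensen's inequality gives $\int_E(\Delta u)^{(k+2)n}\ge(M/2)^{(k+2)n}e_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
Let $x_0\notin\Sigma$. In Section 2.3 take the $f_j$ to be mollifications of $f$, so that they have a common Dini modulus. For any $K>1$ there is a smooth $b$ with $b\le f_j\le Kb$ for all large $j$. Taking $K$ close to one, we see from Section 5 that $\Delta U_j$ is bounded in $L^{(k+2)n}(D)$ for a small ball $D$ about $x_0$.

As in \cite[Section 5.1]{Lyu}, let $x$ maximize $\operatorname{dist}(x,\partial D)\Delta U_j(x)$. If $\Delta U_j(x)\ge1$, Lemma \ref{dini} applies about $x$ with $R=\operatorname{dist}(x,\partial D)/2$ and bounds this maximum. Hence the Hessians of the $U_j$ near $x_0$ lie in a fixed compact set $\mathcal K\subset\Gamma_k$. Passing to the limit, $u$ is a viscosity solution of
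\[
\inf_{H\in\mathcal K}DG(H)[D^2u]=f^{1/k}
\]
near $x_0$. This operator is concave and uniformly elliptic. Viscosity solutions of such equations with Dini continuous right-hand side are $C^2$ (see Kovats \cite{Ko} and Wang \cite{Wa}).
\end{proof}

\end{document}
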